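\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\piv}{piv}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}

\title{A logarithmic bound for hypergraphs without tight cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
B.~Janzer constructed $r$-uniform hypergraphs on $n$ vertices with $\Omega(n^{r-1}\log n/\log\log n)$ edges and no tight cycle, and Letzter showed that a hypergraph with no tight cycle has $O(n^{r-1}(\log n)^5)$ edges. We prove the upper bound $O(n^{r-1}\log n)$ for every fixed $r\geq 3$. This determines the extremal number of tight cycles up to a factor $\log\log n$ in all uniformities. More generally, for $\ell\geq\log n$, having $C_r\ell n^{r-1}$ edges forces a tight cycle of length at least $\ell$, which is best possible up to the constant.
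\end{abstract}

\section{Introduction}

Every graph with $n$ vertices and $n$ edges has a cycle, and trees show that this cannot be improved. For $r$-uniform hypergraphs, or $r$-graphs, the corresponding problem depends on which cycles are forbidden. Berge cycles and loose cycles are fairly well understood (see the survey \cite{V}). This paper is about tight cycles, which have been much harder to handle.

A \emph{tight cycle} of length $\ell>r$ consists of $\ell$ distinct vertices in a cyclic order, with an edge on every $r$ consecutive vertices. Write $f_r(n)$ for the largest number of edges in an $n$-vertex $r$-graph containing no tight cycle. A star gives $f_r(n)\geq\binom{n-1}{r-1}$, and S\'os and Verstra\"ete (see \cite{V}) asked whether equality holds. Huang and Ma \cite{HM} improved the star by a constant factor. Sudakov and Tomon \cite{ST} proved that $f_r(n)\leq n^{r-1}e^{O(\sqrt{\log n})}$. Janzer \cite{J} then showed that $n^{r-1}$ is not the right order of magnitude, by proving $f_r(n)=\Omega(n^{r-1}\log n/\log\log n)$ for $r\geq3$. The best published upper bound, due to Letzter \cite{L}, is $O(n^{r-1}(\log n)^5)$. We show that a single logarithm is enough.

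\begin{theorem}\label{thm:main}
For every fixed $r\geq3$, we have $f_r(n)=O(n^{r-1}\log n)$.
\end{theorem}

This is the case $\ell=\log n$ of the following analogue of the Erd\H{o}s--Gallai theorem \cite{EG}.

\begin{theorem}\label{thm:long}
For every $r\geq3$ there is a constant $C$ such that, if $n\geq2$ and $\ell\geq\log n$, then every $r$-graph with $n$ vertices and at least $C\ell n^{r-1}$ edges contains a tight cycle of length at least $\ell$.
\end{theorem}

Theorem \ref{thm:long} is sharp up to the value of $C$. Indeed, for $2r\leq\ell\leq n$, the $r$-sets meeting a fixed set of $\lceil \ell/r\rceil-1$ vertices form an $r$-graph with $\Omega(\ell n^{r-1})$ edges in which every tight cycle is shorter than $\ell$. Cycles of length linear in $n$ were studied by Allen, B\"ottcher, Cooley and Mycroft \cite{ABCM}.

As in \cite{L,ST}, we pass to an expander and connect $(r-1)$-sets in it by tight paths. We find the expander by optimising a potential, an idea going back to Koml\'os and Szemer\'edi \cite{KS}. To keep paths disjoint we route them through random vertex sets, following Tomon \cite{T}, and we study nested random sets, as Alon, Buci\'c, Sauermann, Zakharov and Zamir \cite{ABSZZ} did for rainbow cycles.

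Such arguments naturally lose a factor $\log\log n$. Suppose the codegrees are at least $d$. If a proportion $2^{-k}$ of the expander has been reached, then expansion guarantees that this proportion doubles once the density of the random set has grown by about $(\log n)/(kd)$. Summing over $k$, one needs $d\gg\log n\log\log n$. The same factor appears in the bound $O(n\log n\log\log n)$ of \cite{ABSZZ} for rainbow cycles, where it is not known whether it can be removed. Our main new step improves $(\log n)/k$ to $((\log n)/k)^{9/10}$, whose sum over the relevant $k$ is $O(\log n)$. It uses the fact that each vertex occurs only once in the link of an $(r-2)$-set, which has no counterpart for colours.

We do not determine the order of $f_r(n)$, and we do not answer Conlon's question (see \cite{J}) on tight cycles of a fixed length. The gap left by Theorem \ref{thm:main} is the following.

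\begin{question}
Is $f_r(n)=O(n^{r-1}\log n/\log\log n)$ for every fixed $r\geq 3$?
\end{question}

\section{Proof of the main result}

Logarithms are natural, and implied constants depend only on $r$. We identify an $r$-graph with its set of edges.

Let $H$ be $r$-partite with parts $V_1,\dots,V_r$, the indices taken modulo $r$. For $e\in H$, let $e_j$ be its vertex in $V_j$, and call $e^j=e\setminus\{e_j\}$ a \emph{face of type $j$}. Given weights $x$ on the edges, $x(F)$ is the total weight of the edges containing the face $F$, and the weight of a set of faces is the sum of their weights. So for a probability measure $\mu$ on $H$, the faces of each type have total measure $1$. For $u\colon H\to[0,\infty)$ we write $\mu[u]=\sum_e\mu(e)u(e)$ and $\Ent(u)=\mu[u\log(u/\mu[u])]$.

For $i\neq j$, call two edges adjacent if they share a face of type $i$ or $j$. The resulting connected components are the \emph{$(i,j)$-components} of $H$. A face of type $i$ or $j$ is said to belong to the component containing its edges. All edges of a component agree outside $V_i\cup V_j$, so
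\begin{equation}\label{eq:star}
\text{distinct faces of type $i$ in an $(i,j)$-component have distinct vertices in $V_j$.}
\end{equation}
For an $(i,j)$-component $\Lambda$ and a real function $u$ on its faces of type $j$, put
\[
D_\Lambda(u)=\sum_{G}\frac1{\mu(G)}\sum_{e,e'\supset G}\mu(e)\mu(e')\,|u(e^j)-u(e'^{\,j})|,
\]
where $G$ runs over the faces of type $i$ in $\Lambda$. Let $D_{ij}(u)$ be the sum of $D_\Lambda(u)$ over all $(i,j)$-components.

Our first lemma provides the expander. Part (b) is a logarithmic Sobolev inequality in which only $O(d)$ edges through each face carry substantial weight. Part (c) says that small sets expand inside each component.

\begin{lemma}\label{lem:measure}
There is $K=K(r)\geq1$ with the following property. Let $H_0$ be an $r$-partite $r$-graph with $N\geq3$ edges, in which every face lies in at least $d\geq1$ edges. Then there are $H\subseteq H_0$ and a probability measure $\mu$ on $H$ satisfying the following.
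\begin{enumerate}
\item[(a)] For all $e\in H$ and all $j$, we have $N^{-K}\leq\mu(e)\leq K\mu(e^j)/d$.
\item[(b)] For every $g\colon H\to[0,\infty)$ there are $\omega_1,\dots,\omega_r\colon H\to[0,K]$, with $\sum_{e\supset G}\omega_i(e)^2\leq4d$ for each face $G$ of type $i$, such that every real function $c$ on the faces satisfies
\[
\Ent(g^2)\leq\log N\sum_i\sum_e\mu(e)\,\omega_i(e)\,\big(g(e)-c(e^i)\big)^2 .
\]
\item[(c)] If $A$ is a non-empty set of faces of type $j$ in an $(i,j)$-component $\Lambda$ of $H$, and $\mu(A)\leq\mu(\Lambda)/2$, then
\[
K D_\Lambda(1_A)\geq\sum_{F\in A}\mu(F)\min\Big\{1,\frac{d\mu(F)}{\mu(A)}\Big\}.
\]
\end{enumerate}
\end{lemma}

The edges through a face of type $j$ have distinct faces of type $i$, and vice versa. So (a) implies that
\begin{equation}\label{eq:small}
\mu(F)\leq K\mu(\Lambda)/d\qquad\text{for every face $F$ of type $i$ or $j$ in an $(i,j)$-component $\Lambda$.}
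\end{equation}

\begin{proof}
Put $M=r^2+2$. For $H\subseteq H_0$ and $x\colon H\to[0,\infty)$ of total weight $|x|$, define
\[
\Psi_H(x)=\sum_F\max_{\phi}\sum_{e\supset F}\phi(e)x(e)
+\sum_{i\neq j}\ \sum_{F\text{ of type }j}\frac{x(F)x(\Lambda)}{x(\Lambda)+d\,x(F)}
+\frac1{\log N}\sum_ex(e)\log\frac{|x|}{x(e)} .
\]
The maximum is over vectors $(\phi(e))_{e\supset F}$ with $0\leq\phi(e)\leq M$ and $\sum\phi(e)^2\leq d$. In the second sum, $\Lambda$ is the $(i,j)$-component of $H$ containing $F$. Terms of weight zero are taken to be $0$.

The function $\Psi_H$ is continuous and homogeneous of degree one. The function $ab/(b+da)$ is concave and increasing in both variables. Hence no term of $\Psi_H(x)$ increases when edges are deleted from $H$ along with their weights.

Choose $H$ and a probability measure $\mu$ on $H$ minimising $\Psi_H(\mu)$, and let $m$ be the minimum. We may assume that $\mu$ is positive on $H$. By homogeneity,
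\begin{equation}\label{eq:min}
\Psi_{H'}(x)\geq m|x|\qquad\text{for all $H'\subseteq H_0$ and $x\colon H'\to[0,\infty)$.}
\end{equation}
For the uniform measure on $H_0$, a face of degree $d'\geq d$ contributes at most $\sqrt{dd'}/N\leq d'/N$ to the first sum. Thus $m\leq r+r(r-1)+1<M$.

Write $P(x)$ for the second sum in $\Psi_H(x)$. The first sum is convex, the other two are differentiable at $\mu$, and $\mu$ minimises $\Psi_H(x)-m|x|$. So the first-order condition gives functions $\phi_1,\dots,\phi_r$ on $H$, where $\phi_j$ attains the maximum for $\mu$ at each face of type $j$, such that
\begin{equation}\label{eq:kkt}
\sum_j\phi_j(e)+\frac{\partial P}{\partial x(e)}(\mu)+\frac{\log(1/\mu(e))}{\log N}=m\qquad\text{for all }e\in H.
\end{equation}

\emph{(a)} All terms in \eqref{eq:kkt} are non-negative, so $\mu(e)\geq N^{-m}$ and $\phi_j(e)\leq m<M$. The constraints $\phi(e)\leq M$ are therefore slack. This means that on the edges through a face $F$ of type $j$,
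\begin{equation}\label{eq:phi}
\phi_j(e)=\sqrt d\,\mu(e)\Big/\Big(\sum_{e'\supset F}\mu(e')^2\Big)^{1/2}.
\end{equation}
If $e$ is the heaviest edge through $F$, then $d\mu(e)^2\leq m^2\sum_{e'\supset F}\mu(e')^2\leq m^2\mu(e)\mu(F)$. This proves (a), and hence \eqref{eq:small}, with $m^2$ in place of $K$ in the upper bounds.

\emph{(b)} We may assume $g\neq0$. Put $x=g^2\mu$, and let $\psi_j$ attain the maximum for $x$ at each face of type $j$. As $P$ is concave and homogeneous, $P(x)\leq\langle\nabla P(\mu),x\rangle$. Also
\[
\sum_e x(e)\log\frac{|x|}{x(e)}=\sum_ex(e)\log\frac1{\mu(e)}-\Ent(g^2).
\]
So \eqref{eq:min} and \eqref{eq:kkt} give
\[
\frac{\Ent(g^2)}{\log N}\leq\sum_j\sum_e\mu(e)\,(\psi_j(e)-\phi_j(e))\,g(e)^2 .
\]
Fix a face $F$ of type $j$. Write $\phi=\phi_j$, $\xi=\psi_j-\phi_j$ and $c=c(F)$, and sum over the edges through $F$. Since $\sum\psi_j^2\leq d=\sum\phi^2$, we have $\sum\xi\phi\leq-\frac12\sum\xi^2$. By \eqref{eq:phi}, $\mu$ is proportional to $\phi$ on these edges, so $\sum\mu\xi\leq-\frac12\sum\mu\xi^2/\phi$. Expanding $g^2$ about $c$,
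\[
\sum\mu\xi g^2\leq\sum\mu\Big(-\frac{c^2\xi^2}{2\phi}+2c\xi(g-c)+\xi(g-c)^2\Big)\leq\sum\mu\,(2\phi+\xi)(g-c)^2 .
\]
Thus (b) holds with $\omega_j=\phi_j+\psi_j\leq 2M$.

\emph{(c)} For each face $G$ of type $i$ in $\Lambda$, split the edges through $G$ into those with $e^j\in A$ and the rest, and delete the lighter class. Since $\min\{a,b\}\leq2ab/(a+b)$, we delete measure at most $D_\Lambda(1_A)$. By \eqref{eq:min}, the value of $\Psi$ drops by at most $mD_\Lambda(1_A)$.

After the deletion, every $(i,j)$-component containing a face of $A$ has weight at most $\mu(A)$. For $F\in A$, put $t=d\mu(F)/\mu(\Lambda)\leq m^2$ and $t'=d\mu(F)/\mu(A)\geq2t$. The term of $F$ in the second sum drops by at least
\[
\frac{\mu(F)}{1+t}-\frac{\mu(F)}{1+t'}\geq\frac{\mu(F)\min\{1,t'\}}{4(1+m^2)} .
\]
No other term increases, so (c) follows for a suitable $K$.
\end{proof}

In the next three lemmas, $H$, $\mu$, $N$, $d$ and $K$ are as in Lemma \ref{lem:measure}. We first restate (c) in the form that we need. Medians are taken with respect to $\mu$.

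\begin{lemma}\label{lem:link}
Let $0<\tau\leq1$. Let $G$ be a face of type $i$ in an $(i,j)$-component $\Lambda$, and let $\Theta$ be a set of at most $4d/\tau^4$ edges through $G$. If $u$ is a real function on the faces $F$ of type $j$ in $\Lambda$, with median $\bar u$, then
\[
d\sum_{e\in\Theta}\mu(e)\,|u(e^j)-\bar u|\leq\tau^2\sum_F\mu(F)\,|u(F)-\bar u|+O(\tau^{-6})\,D_\Lambda(u).
\]
\end{lemma}

\begin{proof}
Let $A$ be as in Lemma \ref{lem:measure}(c), and let $\theta$ be the measure of the edges $e\in\Theta$ with $e^j\in A$. We claim that
\[
d\theta\leq\tau^2\mu(A)+16K^3\tau^{-6}D_\Lambda(1_A).
\]
The lemma follows by integrating this over the sets $\{u>t\}$ for $t>\bar u$ and $\{u<t\}$ for $t<\bar u$.

Suppose that $d\theta>\tau^2\mu(A)$. At least half of $\theta$ comes from edges with $\mu(e)\geq\tau^4\theta/(8d)$. These edges have distinct faces $e^j$. By (a), they satisfy $\mu(e^j)\geq d\mu(e)/K$, and hence $d\mu(e^j)/\mu(A)\geq\tau^6/(8K)$. Now (c) gives $KD_\Lambda(1_A)\geq\frac{d\theta}{2K}\cdot\frac{\tau^6}{8K}$, as claimed.
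\end{proof}

The next lemma is the heart of the proof. In the application, $f(F)$ will be a probability of reaching $F$, and $\delta(F,v)$ will be the influence of the vertex $v$ on that event. A direct use of Lemma \ref{lem:measure}(b) would bound the entropy by $O(\cI\log N)$, with $\cI$ as below. We gain a factor $\tau$, at the price of an error term $\cJ$ which will be very small.

\begin{lemma}\label{lem:key}
Let $0<\tau\leq1$. Let $f$ be a function from the faces to $[0,1]$, and put $\osc(e)=\max_jf(e^j)-\min_jf(e^j)$. Suppose that numbers $\delta(F,v)\geq0$, indexed by faces $F$ and vertices $v$, satisfy
\[
\osc(e)\leq\sum_j\delta(e^j,e_j)\quad\text{for all }e,\qquad\sum_v\delta(F,v)^2\leq\tau^9d\quad\text{for all }F .
\]
Put $\gamma_v(F)=\max\{\delta(F,v)-\tau,0\}$ and
\[
\cI=\frac1d\sum_F\mu(F)\sum_v\delta(F,v),\qquad\cJ=\frac1d\sum_{i\neq j}\sum_vD_{ij}(\gamma_v).
\]
Then there is $g\colon H\to[0,1]$ such that $|g(e)-f(e^j)|\leq\osc(e)$ for all $e$ and $j$, and
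\[
\Ent(g^2)=O(\log N)\,(\tau\cI+\tau^{-6}\cJ).
\]
\end{lemma}

\begin{proof}
The hypotheses and Lemma \ref{lem:measure}(a) give
\begin{equation}\label{eq:basic}
\mu[\osc]\leq K\cI,\qquad D_{ij}(f)\leq2K\cI,\qquad\sum_v\gamma_v(F)\leq\tau^8d .
\end{equation}
For an edge $e$, write $a_j=f(e^j)$ and $b_j=\gamma_{e_j}(e^j)$, and define
\[
g(e)=\frac{\sum_j(b_j+\tau)a_j}{\sum_j(b_j+\tau)} .
\]
This is an average of the $a_j$, so $|g(e)-a_j|\leq\osc(e)$. Note that the denominator is at least $\osc(e)$.

Take the weights $\omega_i$ given by Lemma \ref{lem:measure}(b), and fix $i$. It suffices to choose numbers $c(G)$, for the faces $G$ of type $i$, such that
\begin{equation}\label{eq:goal}
\sum_e\mu(e)\,\omega_i(e)\,(g(e)-c(e^i))^2=O(\tau\cI+\tau^{-6}\cJ).
\end{equation}

Let $G$ be such a face and let $j\neq i$. Let $\Lambda$ be the $(i,j)$-component containing $G$, and let $v$ be the vertex of $G$ in $V_j$. Define $\beta_j(G)$ and $\bar a_j(G)$ to be medians of $\gamma_v$ and of $f$ on the faces of type $j$ in $\Lambda$. Put $\beta(G)=\sum_{j\neq i}\beta_j(G)$ and
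\[
c(G)=\begin{cases}f(G)&\text{if }\beta(G)\leq\tau,\\ \sum_{j\neq i}\beta_j(G)\bar a_j(G)/\beta(G)&\text{otherwise.}\end{cases}
\]
A median of a non-negative function is at most twice its mean. So by \eqref{eq:star}, each $(i,j)$-component $\Lambda$ satisfies
\begin{equation}\label{eq:beta}
\mu(\Lambda)\sum_{G}\beta_j(G)\leq2\sum_F\mu(F)\sum_v\gamma_v(F)\leq2\tau^8d\,\mu(\Lambda),
\end{equation}
where $G$ and $F$ run over its faces of types $i$ and $j$. The middle expression, summed over all $(i,j)$-components, is at most $2d\cI$. Together with \eqref{eq:small}, this gives
\begin{equation}\label{eq:beta2}
\sum_G\mu(G)\beta(G)=O(\cI).
\end{equation}

Let $\Theta$ be the set of edges with $\omega_i(e)>\tau^2$. For every edge $e$ we have $(g(e)-c(e^i))^2\leq2\osc(e)+2\beta(e^i)/\tau$. So by \eqref{eq:basic} and \eqref{eq:beta2}, the edges outside $\Theta$ contribute $O(\tau\cI)$ to \eqref{eq:goal}.

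Now let $e\in\Theta$ and $G=e^i$. We drop $G$ from the notation, and put
\[
\eta(e)=\sum_{j\neq i}|b_j-\beta_j|,\qquad\zeta(e)=\sum_{j\neq i}\beta_j|a_j-\bar a_j| .
\]
If $\beta\leq\tau$, then $c=a_i$, and the definition of $g$ gives
\[
|g(e)-c|\leq\sum_{j\neq i}(b_j+\tau)\leq\eta(e)+r\tau .
\]
If $\beta>\tau$, put $c'=\sum_{j\neq i}\beta_ja_j/\beta$. Then $|c-c'|\leq\min\{1,\zeta(e)/\tau\}$. Since $\sum_{j\neq i}\beta_j(a_j-c')=0$ and $|a_j-c'|\leq\osc(e)$ for all $j$, the definition of $g$ gives
\[
|g(e)-c'|\leq\eta(e)+b_i+r\tau .
\]
Both $|g(e)-a_i|$ and $|g(e)-c'|$ are also at most $\osc(e)\leq1$. So in either case
\begin{equation}\label{eq:four}
(g(e)-c)^2\leq2\Big(r\tau\osc(e)+\frac{\beta b_i}{\tau}+\eta(e)+\frac{\zeta(e)}\tau\Big).
\end{equation}
We sum the four terms over $\Theta$ with weights $\mu(e)$. The first gives $O(\tau\cI)$. By Lemma \ref{lem:measure}(a) and \eqref{eq:basic}, $\sum_{e\supset G}\mu(e)b_i\leq K\tau^8\mu(G)$, so the second gives $O(\tau^7\cI)$ by \eqref{eq:beta2}.

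For the other two terms, note that at most $4d/\tau^4$ edges of $\Theta$ pass through any face $G$ of type $i$. Apply Lemma \ref{lem:link} to each $G$ and $j$ with $u=\gamma_v$, where $v$ is the vertex of $G$ in $V_j$. We have $\sum_F\mu(F)|u(F)-\bar u|\leq\sum_F\mu(F)u(F)$, and by \eqref{eq:star} each $v$ arises at most once in each component. Hence
\[
\sum_{e\in\Theta}\mu(e)\eta(e)=O(\tau^2\cI+\tau^{-6}\cJ).
\]
Finally, apply Lemma \ref{lem:link} with $u=f$, multiply by $\beta_j(G)$, and use \eqref{eq:beta} and \eqref{eq:basic}:
\[
\sum_{e\in\Theta}\mu(e)\zeta(e)\leq\frac1d\sum_{j\neq i}\sum_\Lambda\sum_G\beta_j(G)\Big(\tau^2\mu(\Lambda)+O(\tau^{-6})D_\Lambda(f)\Big)=O(\tau^2\cI).
\]
As $\omega_i\leq K$, these estimates and \eqref{eq:four} prove \eqref{eq:goal}.
\end{proof}

We can now connect faces through a random set. A \emph{path} is a sequence of at least $r-1$ distinct vertices which visits the parts in increasing cyclic order, and in which any $r$ consecutive vertices form an edge of $H$. It goes \emph{from} the set of its first $r-1$ vertices \emph{to} the set of its last $r-1$ vertices. A \emph{$p$-random} set contains each vertex independently with probability $p$.

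\begin{lemma}\label{lem:connect}
For every $\varepsilon>0$ there is $C=C(r,\varepsilon)$ such that the following holds if $d\geq C\log N$. Let $X$ be a face of $H$ and let $S$ be a $\frac13$-random set. With probability at least $1-\varepsilon$, the faces $F$ of type $1$ for which there is a path from $X$ to $F$ inside $S\cup X\cup F$ have measure at least $2/3$.
\end{lemma}

\begin{proof}
For any vertex set $S$, let $R(S)$ be the set of faces $F$, of all types, for which there is a path from $X$ to $F$ inside $S\cup F$. Let $Z(S)$ be the measure of the faces in $R(S)$ that are contained in $S$. Both are increasing in $S$. Give the vertices independent uniform labels in $[0,1]$, and let $S_p$ be the set of vertices with label at most $p$. Throughout, $p\in[\frac16,\frac13]$, and all integrals are over this interval.

\medskip\noindent\emph{Step 1: pivotal vertices.} Fix $t>0$. Let $h(S,F)=1$ if $F\in R(S)$ and $Z(S\cup F)\leq t$, and let $h(S,F)=0$ otherwise. This is the product of an increasing and a decreasing function of $S$, and it does not depend on $S\cap F$. Put
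\[
\piv(S,F,v)=|h(S\cup\{v\},F)-h(S\setminus\{v\},F)|,\qquad I(p)=\sum_F\mu(F)\sum_v\E\piv(S_p,F,v).
\]
Let $\kappa(S,e)=1$ if $h(S,\cdot)$ is not constant on the faces of $e$, and $\kappa(S,e)=0$ otherwise. We claim that
\begin{equation}\label{eq:piv}
\kappa(S,e)\leq\sum_j\piv(S,e^j,e_j).
\end{equation}
If $\kappa(S,e)=1$, then there is $j$ with $h(S,e^j)=1$ and $h(S,e^{j+1})=0$. Suppose that $\piv(S,e^j,e_j)=0$. Then $e^j\in R(S\setminus\{e_j\})$ and $Z(S\cup e)\leq t$. The corresponding path to $e^j$ avoids $e_j$, and appending $e_j$ shows that $e^{j+1}\in R(S\cup\{e_{j+1}\})$. Thus $h(S\cup\{e_{j+1}\},e^{j+1})=1$, so $\piv(S,e^{j+1},e_{j+1})=1$. This proves \eqref{eq:piv}. With Lemma \ref{lem:measure}(a), it gives
\begin{equation}\label{eq:kappa}
\E\,\mu[\kappa(S_p,\cdot)]\leq KI(p)/d .
\end{equation}

Let $\mathcal A_F$ be the event that $h(S_p,F)=1$ for some $p$. It is independent of the event $F\subseteq S_{1/6}$. If both events hold, then $F$ is counted by $Z(S_p)$ for some $p$ with $Z(S_p)\leq t$. The families counted by $Z(S_p)$ are nested, so all such $F$ together have measure at most $t$. Hence $\sum_F\mu(F)\Prob(\mathcal A_F)\leq6^{r-1}t$.

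As $p$ increases, $h(S_p,F)$ changes at most twice, and only if $\mathcal A_F$ holds. Conditioning on the label of each vertex in turn, as in Russo's formula \cite{R}, shows that the expected number of changes is $\int\sum_v\E\piv(S_p,F,v)\,dp$. We conclude that
\begin{equation}\label{eq:russo}
\int I(p)\,dp=O(t)\qquad\text{and}\qquad\E\sum_F\mu(F)h(S_p,F)=O(t)\quad\text{for each }p .
\end{equation}

\medskip\noindent\emph{Step 2: small values of $Z$.} Let $k$ be an integer with $18\leq k\leq2K\log N$, and take $t=2^{-k}$. We show that
\begin{equation}\label{eq:level}
\int\Prob\big(t/2<Z(S_p)\leq t\big)\,dp=O\bigg(\frac1d\Big(\frac{\log N}k\Big)^{9/10}+2^{-k/3}\bigg).
\end{equation}
Put $\tau=(k/(2K\log N))^{1/10}$ and $\rho=8/(\tau^9d)$. If $C$ is large then $1/d\leq\rho\leq1$. Fix $p$ and write $S=S_p$. Obtain $S'$ from $S$ by resampling the membership of each vertex independently with probability $\rho$, so that $S'$ is again $p$-random. Define
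\[
f(F)=\E[h(S',F)\mid S],\qquad\delta(F,v)=\E[\piv(S',F,v)\mid S].
\]

We check the hypotheses of Lemma \ref{lem:key}. The first follows from \eqref{eq:piv}. Given $S$, the events $v\in S'$ are independent, with probabilities $q_v$ satisfying $q_v(1-q_v)\geq\rho p(1-p)\geq\rho/8$. For a monotone $\{0,1\}$-valued function of $S'$, the covariance with $1_{v\in S'}$ is $\pm q_v(1-q_v)$ times the probability that $v$ is pivotal. By Bessel's inequality, the squares of these probabilities sum to at most $2/\rho$. As $h(\cdot,F)$ is a product of two such functions, $\sum_v\delta(F,v)^2\leq8/\rho=\tau^9d$. So Lemma \ref{lem:key} applies for every $S$. Let $g$, $\cI$ and $\cJ$ be as there, and note that $\E\cI=I(p)/d$.

To bound $\cJ$, let $W(F,v)$ be the indicator of $\delta(F,v)>\tau$. It depends only on $S\setminus\{v\}$, and $\sum_vW(F,v)\leq\tau^7d$. For faces $F,F'$, write $\Delta(T)=|h(T,F)-h(T,F')|$. Then
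\[
|\delta(F,v)-\delta(F',v)|\leq\E\big[\Delta(S'\cup\{v\})+\Delta(S'\setminus\{v\})\mid S\big].
\]
The event $v\in S'$ has probability $p$ and is independent of the pair $(S\setminus\{v\},S'\setminus\{v\})$. Therefore
\[
\sum_v\E\big[W(F,v)\,|\delta(F,v)-\delta(F',v)|\big]\leq6\sum_v\E\big[W(F,v)\Delta(S')\big]\leq6\tau^7d\,\E\Delta(S').
\]
Since $|\gamma_v(F)-\gamma_v(F')|\leq(W(F,v)+W(F',v))\,|\delta(F,v)-\delta(F',v)|$, we get
\[
\sum_v\E|\gamma_v(F)-\gamma_v(F')|\leq12\tau^7d\,\E\Delta(S').
\]
If $F=e^j$ and $F'=e'^{\,j}$, where $e$ and $e'$ share a face, then $\Delta(S')\leq\kappa(S',e)+\kappa(S',e')$. So \eqref{eq:kappa} gives $\E\cJ=O(\tau^7I(p)/d)$, and Lemma \ref{lem:key} yields
\begin{equation}\label{eq:ent}
\E\Ent(g^2)=O\big(\tau I(p)\log N/d\big).
\end{equation}

Next we compare $g$ with $h$. Passing from $S$ to $S'$ one vertex at a time shows that $\E|f(F)-h(S,F)|\leq\rho\sum_v\E\piv(S,F,v)$. Hence, by \eqref{eq:basic}, the quantity
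\[
Y=\sum_j\sum_e\mu(e)\,|g(e)-h(S,e^j)|\leq\sum_F\mu(F)\,|f(F)-h(S,F)|+r\mu[\osc]
\]
satisfies $\E Y=O(\rho I(p))$.

Put $B=\sum_F\mu(F)h(S,F)$, and suppose that
\[
t/2<Z(S)\leq t,\qquad Y\leq t/8,\qquad B\leq t^{2/3}.
\]
Then $B\geq Z(S)>t/2$. It follows that $r\mu[g^2]\geq B-2Y\geq t/4$ and $r\mu[g]\leq B+Y\leq2t^{2/3}$. By Jensen's inequality,
\[
\Ent(g^2)\geq\mu[g^2]\log\frac{\mu[g^2]}{\mu[g]^2}\geq\frac t{4r}\log 2^{k/3-3}=\Omega(kt).
\]
Applying Markov's inequality to $Y$, $B$ and $\Ent(g^2)$, and using \eqref{eq:russo} and \eqref{eq:ent}, we obtain
\[
\Prob\big(t/2<Z(S_p)\leq t\big)=O\Big(\frac{\rho I(p)}t+t^{1/3}+\frac{\tau I(p)\log N}{ktd}\Big).
\]
Integrating with \eqref{eq:russo} and substituting the values of $\tau$ and $\rho$ proves \eqref{eq:level}.

\medskip\noindent\emph{Step 3: large values of $Z$.} Let $a(S)$ be the measure of the faces of type $1$ in $R(S)$, and fix an integer $k_0\geq18$. Take $t=r$, so that $h(S,\cdot)$ is the indicator of $R(S)$. Lemma \ref{lem:measure}(b), with $g(e)=h(S,e^1)$ and $c=h(S,\cdot)$, gives
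\[
a(S)\log(1/a(S))\leq rK\log N\cdot\mu[\kappa(S,\cdot)].
\]
Also $Z(S)\leq r\big(a(S)+\mu[\kappa(S,\cdot)]\big)$. So if $Z(S)>2^{-k_0}$ and $a(S)<2/3$, then $\mu[\kappa(S,\cdot)]\geq c_0/\log N$ for some $c_0=c_0(r,k_0)>0$. By \eqref{eq:kappa} and \eqref{eq:russo},
\begin{equation}\label{eq:top}
\int\Prob\big(Z(S_p)>2^{-k_0}\text{ and }a(S_p)<2/3\big)\,dp=O\Big(\frac{\log N}{c_0d}\Big).
\end{equation}

\medskip\noindent\emph{Step 4: summing over the levels.} Suppose that $X\subseteq S_{1/6}$ and $a(S_{1/3})<2/3$. Then for every $p$ we have $Z(S_p)\geq\mu(X)\geq N^{-K}$ and $a(S_p)<2/3$. So for every $p$, either the event in \eqref{eq:top} holds, or the event in \eqref{eq:level} holds for some $k$ with $k_0\leq k\leq2K\log N$. Since $\sum_{k\leq2K\log N}((\log N)/k)^{9/10}=O(\log N)$, we get
\[
\Prob\big(a(S_{1/3})<2/3\ \big|\ X\subseteq S_{1/6}\big)=O\Big(2^{-k_0/3}+\frac{\log N}d+\frac{\log N}{c_0d}\Big).
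\]
This is at most $\varepsilon$ if we choose first $k_0$ and then $C$ large enough. Conditioned on $X\subseteq S_{1/6}$, the set $S_{1/3}$ is the union of $X$ and a $\frac13$-random set, so the lemma follows.
\end{proof}

The conclusions of Lemma \ref{lem:measure} do not depend on the order of the parts. Reversing the cyclic order, we see that Lemma \ref{lem:connect} also holds for paths from $F$ to $X$.

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:long}]
It suffices to prove Theorem \ref{thm:long}. Let $C$ be large and put $d=C\ell\,r!/r^r$. A random partition of the vertices gives an $r$-partite subgraph with at least $dn^{r-1}$ edges. Repeatedly delete all edges through a face of degree less than $d$. This removes fewer than $dn^{r-1}$ edges, and leaves a non-empty $H_0$ in which every face has degree at least $d$. The number $N$ of its edges satisfies $3\leq d\leq N\leq n^r$, so $d/\log N\geq Cr!/r^{r+1}$. Let $H$ and $\mu$ be given by Lemma \ref{lem:measure}.

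Assign each vertex independently and uniformly to one of three sets $T_1,T_2,T_3$. Call a face $X$ \emph{good} if the conclusion of Lemma \ref{lem:connect} holds for paths from $X$ with $S=T_1$, and also for paths to $X$ with $S=T_2$. Taking $\varepsilon=3^{-r}/(4r)$, each face is good with probability at least $1-2\varepsilon$. So we can fix the partition so that the edges which lie inside $T_3$ and have only good faces have measure at least $3^{-r}-2r\varepsilon=3^{-r}/2$.

Put $c=3^{-r}/(4rK)$. Among these edges, repeatedly delete all edges through a face that lies in fewer than $cd$ of the remaining ones. By Lemma \ref{lem:measure}(a), this removes measure at most $rcK=3^{-r}/4$, so some edges remain. In the remaining edges we can greedily build a path $P$ with $\lfloor cd\rfloor\geq\max\{\ell,2r\}$ vertices. It lies inside $T_3$, and it goes from a good face $X^-$ to a good face $X^+$.

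By Lemma \ref{lem:measure}(a), the edges through any one vertex have measure at most $K/d$. So the faces of type $1$ that meet $P$ have measure at most $cK<1/3$. Hence there is a face $F$ of type $1$, disjoint from $P$, with a path from $X^+$ to $F$ inside $T_1\cup X^+\cup F$ and a path from $F$ to $X^-$ inside $T_2\cup F\cup X^-$. These two paths and $P$ meet only in the faces $X^+$, $F$ and $X^-$ at their ends. Together they form a tight cycle of length at least $\ell$.
\end{proof}

\end{document}
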